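\documentclass[reqno]{amsart}

\usepackage{amssymb, url, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}

\title[Similarity classes of triangles]{Similarity classes of triangles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a set of $n$ points in the plane, not all on a line. By work of Solymosi and Tardos, $A$ spans $\gg n^2/\log n$ pairwise non-similar triangles, and Rudnev suggested that the logarithm is unnecessary. We prove the sharp bound $\gg n^2$. The same bound holds for the number of ratios $(c-a)/(b-a)$ formed from any $n\geq3$ complex numbers.
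\end{abstract}
\maketitle

\section{Introduction and statement of result}

Let $A$ be a set of $n$ points in the plane, which we identify with $\mathbb{C}$. The shape of a triple $T=(a,b,c)$ of distinct points is recorded by its ratio $r(T)=(c-a)/(b-a)$. Write $R(A)$ for the set of ratios of triples from $A$. Estimating $|R(A)|$ from below is the analogue, for the group of similarities, of Erd\H{o}s' distinct distances problem. Since $|R(A)|\leq |A-A|^2$, a progression or a square grid has $|R(A)|\ll n^2$.

In the other direction, a theorem of Solymosi and Tardos \cite{SoTa} from 2007 gives
\begin{equation}\label{old}
|R(A)|\gg \frac{n^2}{\log n}.
\end{equation}
Rudnev \cite{Rud} recorded the corresponding bound for similarity classes of triangles when no line contains more than half of $A$. For congruence classes he deduced the sharp bound $\gg n^2$ from the work of Guth and Katz \cite{GK}, and he suggested that the logarithm for similarity classes is an artefact of the method. For real sets, (\ref{old}) is also the three-variable expander bound of Jones \cite{Jones}; it was reproved by Roche-Newton \cite{RN} and applied to difference sets by Shkredov \cite{Shk}. With a fourth variable, bounds of order $n^2$ are known: see Ungar \cite{Ungar} for $(A-A)/(A-A)$ with $A$ real, and Balog and Roche-Newton \cite{BRN} for $(A+A)/(A+A)$. As far as we know, (\ref{old}) has not been improved, even for real sets.

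The proofs of (\ref{old}) count pairs of triples with equal ratio and apply the Cauchy--Schwarz inequality. This must lose a logarithm, as for $A=\{1,\ldots,n\}$ the number of such pairs has order $n^4\log n$. We avoid this second moment and obtain the following.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ such that every set $A$ of $n\geq 3$ complex numbers satisfies
$$|R(A)|\geq c_0n^2.$$
If the points of $A$ are not collinear, then $|R(A)\setminus\mathbb{R}|\geq c_0n^2$.
\end{theorem}

\begin{remark}
The ratio $r(T)$ is a cross-ratio with one entry at infinity. After a M\"obius transformation, the first bound applies to cross-ratios with any one fixed entry, which is the form considered in \cite{Jones}.
\end{remark}

\begin{corollary}\label{cor}
The least number of similarity classes of non-degenerate triangles spanned by $n$ non-collinear points in the plane has order $n^2$.
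\end{corollary}
\begin{proof}
A triple is non-collinear exactly when its ratio is not real, and a similarity class accounts for at most $12$ ratios. The lower bound therefore follows from Theorem \ref{main}. For the upper bound, take $n$ non-collinear points of a square grid of side $\lceil\sqrt n\,\rceil$.
\end{proof}

The guiding principle is that many pairs $(b-a,c-a)$ can share a ratio only if they tend to have large common divisors, and that this is rare. For intervals modulo a prime, Kerr, Punch and Trudgian \cite{KPT} use this principle in place of a second moment to remove the logarithm from Burgess' bound. To give it a meaning for arbitrary sets, we pass to a number field and use the product formula. That device, together with the comparison of a fibre with the whole set on balls at every place, is due to OpenAI \cite{OAI}, in their work on pinned distances. Our extremal choice of $A$ and our deletion of atypical points also have counterparts there. The fibres in \cite{OAI} have size a power of $n$, whereas ours need only exceed a large constant; most of our work goes into dealing with this.

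In \S\ref{prelim} we choose an extremal counterexample and estimate common divisors. We complete the proof of Theorem \ref{main} in \S\ref{proof}, and list in \S\ref{further} some questions that remain.

\section{Preliminary lemmas}\label{prelim}

All implied constants are absolute, and $x^+=\max(x,0)$. A \emph{triple} is an ordered triple of distinct points, and its first entry is its \emph{pin}. The triples with a given pin and a given ratio form a \emph{fibre}. Thus $T=(a,b,c)$ and $T'=(a,b',c')$ lie in the same fibre exactly when
\begin{equation}\label{lambda}
b'-a=\lambda(b-a),\qquad c'-a=\lambda(c-a)
\end{equation}
for some $\lambda\neq0$. For a finite set $V$, let $\nu_V(T)$ be the number of triples from $V$ in the fibre of $T$, and let $\mu_V(T)$ be the number of triples from $V$ with ratio $r(T)$.

We use one incidence theorem, namely \cite[Theorem 3]{SoTa}.

\begin{lemma}[Solymosi and Tardos]\label{rich}
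Let $A\subset\mathbb{C}$ have $n$ elements and let $2\leq k\leq n$. There are $O(n^4/k^3)$ invertible maps $z\mapsto \lambda z+\lambda'$ that send at least $k$ points of $A$ into $A$.
\end{lemma}

\subsection{An extremal counterexample}

\begin{lemma}\label{extremal}
Suppose that Theorem \ref{main} is false. Then for arbitrarily large $N$ there is a set $A$ of $n\geq N$ algebraic numbers with the following properties.
\begin{enumerate}
\item[(i)] All but $O(N^{-1/400}n^3)$ elements of $A^3$ are triples with $\nu_A(T)\geq N$.
\item[(ii)] Each $V\subseteq A$ has a subset $V_0$, with $|V_0|\leq n/\log N$, such that every $a\in V\setminus V_0$ is the pin of at least $N^{-0.01}n^2$ triples $T\in V^3$ satisfying
\begin{equation}\label{useful}
\nu_V(T)\leq N^{1.02},\qquad \mu_V(T)\geq N^{-0.02}n.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If the first assertion of the theorem fails, call every triple \emph{proper} and put $m(A)=1$. Otherwise, call the non-collinear triples proper, and let $m(A)$ be the largest number of collinear points in $A$. In either case at most $3m(A)|A|^2$ elements of $A^3$ are not proper triples. Let $R^*(A)$ be the set of ratios of proper triples. In the second case we shall use the following fact. If $a$ lies off a line $\ell$, then the triples $(a,b,c)$ with $b,c\in\ell$ have distinct ratios, because $a+r(\ell-a)$ meets $\ell$ only once when $r\notin\mathbb{R}$.

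Fix a large integer $N_0$. For an integer $N\geq N_0$ and a non-empty set $A$ of size $n$, call $(A,N)$ \emph{admissible} if
$$m(A)\leq n/10,\qquad |R^*(A)|\leq N^{0.01}n^2,$$
and at most $N^{-1/200}n^3$ proper triples have $\nu_A(T)<N$. An admissible pair has some triple with $\nu_A(T)\geq N$, so $N\leq n$. Moreover $m=m(A)$ satisfies
\begin{equation}\label{lines}
m\ll N^{-1/400}n.
\end{equation}
This is clear in the first case. In the second, each pin has at most $n^2/N$ fibres of size at least $N$, so the fact above gives $(n-m)(m(m-1)-n^2/N)\leq N^{-1/200}n^3$. Hence admissible pairs satisfy (i).

By assumption there is a set with $1\leq |R^*(A)|\leq n^2/N_0^2$. It has $m(m-1)\leq|R^*(A)|$, and at most $nN_0|R^*(A)|$ of its proper triples have $\nu_A(T)<N_0$. It is therefore admissible with $N=N_0$. Among all admissible pairs whose set is contained in this one, choose $(A,N)$ with $N$ maximal.

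Given $V\subseteq A$, let $V_0$ consist of the points of $V$ that are the pin of fewer than $N^{-0.01}n^2$ triples satisfying (\ref{useful}). Put $N_1=\lceil N^{1.01}\rceil$, and consider the proper triples $T\in V_0^3$ with $\nu_{V_0}(T)<N_1$. At most $N_1N^{-1.02}n^3$ of them violate the first condition in (\ref{useful}), at most $|R^*(A)|N^{-0.02}n$ violate the second, and at most $N^{-0.01}n^3$ satisfy both. There are thus $O(N^{-0.01}n^3)$ in all. If $|V_0|>n/\log N$, this and (\ref{lines}) show that $(V_0,N_1)$ is admissible, contrary to the choice of $N$. This proves (ii).

Finally, consider the $\mathbb{Q}$-algebra generated by $A$ and the inverses of the non-zero elements of $A-A$ and $R(A)-R(A)$. By the Nullstellensatz it has a homomorphism onto a number field. This map is injective on $A$ and on $R(A)$, so it preserves every $\nu_V$ and $\mu_V$.
\end{proof}

\subsection{Heights}

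From now on $A$ is a set of $n$ elements of a number field $K$. For each place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and let $B(a,\rho)$ be the closed ball of centre $a$ and radius $\rho$. \emph{Every sum over $v$ carries the weights $[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$, which we suppress.} Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise, so that $\sum_v\epsilon_v=1$. For $\lambda\neq0$, the product formula $\sum_v\log|\lambda|_v=0$ shows that the Weil height satisfies
$$h(\lambda)=\sum_v\log^+|\lambda|_v=\frac12\sum_v\bigl|\log|\lambda|_v\bigr|.$$
We also have $h(1-\lambda)\leq h(\lambda)+\log2$; see \cite[Chapter 1]{BG}.

When a pin $a$ and a place $v$ are understood, write $x_b=\log|b-a|_v$. Then
$$D_a(b,y)=h\Bigl(\frac{y-a}{b-a}\Bigr)=\frac12\sum_v|x_b-x_y|$$
is a pseudometric on $A\setminus\{a\}$. With the notation of (\ref{lambda}), we obtain a pseudometric on each fibre by setting $h(T,T')=h(\lambda)=D_a(b,b')=D_a(c,c')$.

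For $U\subseteq A$ and $t>0$, let $\rho_v(a;U,t)$ be the least $\rho$ with $|U\cap B(a,\rho)|\geq tn$, or $\infty$ if there is none. Fix a sufficiently small $\tau$ with $\tau n>1$. For $V\subseteq A$ with $|V|\geq n/2$, and $T,T'$ as in (\ref{lambda}), put
\begin{equation}\label{G}
\begin{split}
G_v&=\min\Bigl\{\log^+|\lambda|_v,\ \bigl(\log\rho_v(a;V,\tau)-\max(x_b,x_c)\bigr)^+\Bigr\},\\
G_V(T,T')&=\sum_vG_v\leq h(T,T').
\end{split}
\end{equation}
When $V$ is an interval of integers, the finite places here measure, roughly, the part of the denominator of $\lambda$ coming from prime powers above $1/\tau$ that divide both $b-a$ and $c-a$. Our aim is to show that $G_V$ is usually much smaller than $h$.

\subsection{Common divisors}

We must treat all sizes of $h$ at once, and allow $V$ to vary with that size. Let $0\leq k_0\leq k_1$ be integers, and let
$$A_{k_0}\subseteq A_{k_0+1}\subseteq\cdots\subseteq A_{k_1}\subseteq A,\qquad |A_{k_0}|\geq n/2.$$
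In the rest of this section $k$ runs over $[k_0,k_1]$. For $j\geq0$ put
$$\tau_j=\tau^{3^j},\qquad M_j=\tau_j^{-2},\qquad \theta_j=\tau_j^{1/30},\qquad C=3^{55}.$$

For $j\geq1$ and distinct $a,b\in A$, let $\sigma_j(a,b)$ be the least radius of a closed $D_a$-ball about $b$ containing at least $M_j$ points of $A\setminus\{a\}$, or $\infty$ if there is none. Since $D_b(a,y)\leq D_a(b,y)+\log2$ for $y\neq a,b$, we have
\begin{equation}\label{sym}
\sigma_j(b,a)\leq\sigma_j(a,b)+\log2.
\end{equation}
Let $\Gamma_{j,k}$ be the graph joining $a$ and $b$ when $\sigma_j(a,b)$ and $\sigma_j(b,a)$ are both at most $C2^k$. Put $U_{0,k}=A_k$, and let $U_{j,k}$ be the largest subset of $U_{j-1,k}$, possibly empty, in which every point has at least $\theta_jn$ neighbours in $\Gamma_{j,k}$. These graphs and sets increase with $k$ and decrease with $j$. Given $a$, $k$ and $v$, put
$$\rho_j=\min_{0\leq i\leq j}\rho_v(a;U_{i,k},\tau_i),\qquad P_j=\{y\in U_{j,k}:|y-a|_v<\rho_j\},$$
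so that $|P_j|<\tau_jn$. The radii $\rho_j$ are positive, since $U_{j,k}$ is empty when $j\geq1$ and $M_j\geq n$. For $j\geq1$ and $a\neq b$, put
$$\eta_{j,k,v}(a,b)=\one(a,b\in U_{j,k})\bigl(\log\rho_{j-1}-\max(x_b,\log\rho_j)\bigr)^+.$$
The second part of the next lemma is a form of Gallagher's larger sieve \cite{Gal}.

\begin{lemma}\label{sieve}
The following statements hold.
\begin{enumerate}
\item[(i)] There is a set of $O(\tau^{1/10}n^2)$ \emph{exceptional} pairs such that, for all $j\geq1$ and all $k$, each non-exceptional edge of $\Gamma_{j,k}$ with both ends in $A_k$ has both ends in $U_{j,k}$.
\item[(ii)] For each $j\geq1$,
$$\sum_k2^{-k}\sum_{a\neq b}\sum_v\eta_{j,k,v}(a,b)\ll\theta_j^{-2}n^2.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), fix $j$ and put $U_{j,k_1+1}=A$. For $k=k_1,\ldots,k_0$ in turn, we obtain $U_{j,k}$ from $U_{j,k+1}\cap U_{j-1,k}$ by deleting, one at a time, points with fewer than $\theta_jn$ remaining neighbours in $\Gamma_{j,k}$. When a point is deleted, declare its remaining edges exceptional. This produces at most $\theta_jn^2$ pairs. An edge of $\Gamma_{j,k}$ inside $U_{j-1,k}$ has the same property for all larger $k$. So if it is not inside $U_{j,k}$, it was declared exceptional when the first of its ends was deleted. Now take the union over $j$, and use induction on $j$.

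For (ii), we may assume that $M_j\leq n-1$. For each $p\in A$, go through the points $y\neq p$ in increasing order of $\sigma_j(p,y)$. Make $y$ a centre if its $D_p$-ball of radius $\sigma_j(p,y)$ is disjoint from the corresponding balls of the earlier centres. There are at most $n/M_j$ centres, and we can assign each $y$ to a centre within distance $2\sigma_j(p,y)$. Given $k$, the points $y$ with $\sigma_j(p,y)\leq C2^k$ that are assigned to one centre form a \emph{block} at $p$. Define
$$F_{k,v}(s)=\sum_p\sum_S\frac1{|S|}\#\bigl\{(y,y')\in S^2:0<|y-y'|_v\leq2^{\epsilon_v}e^s<|y-p|_v\bigr\},$$
where $S$ runs over the non-empty blocks at $p$. For distinct $y,y'\in S$,
$$\sum_v\log^+\frac{|y-p|_v}{|y-y'|_v}\leq D_p(y,y')+\log2\leq2\sigma_j(p,y)+2\sigma_j(p,y')+1.$$
It follows that
\begin{equation}\label{Fupper}
\sum_k2^{-k}\sum_v\int F_{k,v}(s)\,ds\leq\sum_{p\neq y}\ \sum_{k:\,C2^k\geq\sigma_j(p,y)}\frac{4\sigma_j(p,y)+1}{2^k}\ll n^2.
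\end{equation}

Now fix $k,v,s$ and write $U=U_{j,k}$. Call $a\in U$ \emph{active} if $\rho_j\leq e^s<3^{-\epsilon_v}\rho_{j-1}$. Then $Y_a=U\cap B(a,e^s)$ has at least $\tau_jn$ points, while $B(a,3^{\epsilon_v}e^s)$ contains fewer than $\tau_{j-1}n\leq\theta_jn/2$ points of $U$. So each $y\in Y_a$ has at least $\theta_jn/2$ neighbours outside the latter ball. Consider the blocks $S$ at all points $p$ outside that ball, and put $m_S=|S\cap Y_a|$. We have $\sum m_S\geq\theta_jn|Y_a|/2$ and $\sum|S|\leq n^2$, and the number of blocks is at most $\tau_j^2n^2\leq\theta_jn|Y_a|/4$. By the Cauchy--Schwarz inequality, the terms of $F_{k,v}(s)$ with $y,y'\in Y_a$ contribute at least
$$\sum\frac{m_S(m_S-1)}{|S|}\geq\frac1{n^2}\Bigl(\sum(m_S-1)^+\Bigr)^2\geq\frac{\theta_j^2|Y_a|^2}{16}.$$
A ball of radius $e^s$ is a union of six sets of diameter at most $e^s$. Hence, for each $y$, the sum of $1/|Y_a|$ over the active $a$ with $y\in Y_a$ is at most $6$. Dividing by $|Y_a|$ and summing over $a$, we find that
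$$\sum_{a\text{ active}}|Y_a|\ll\theta_j^{-2}F_{k,v}(s).$$
The integral of the left side over $s$ is at least $\sum_{a\neq b}\eta_{j,k,v}(a,b)-\epsilon_vn^2\log3$, and so (ii) follows from (\ref{Fupper}).
\end{proof}

The sieve is useful when many points lie at small $D_a$-distance from $b$. When there are few, we use the independence of $b$ and $c$ instead. Together, the two arguments give the estimate that we need.

\begin{lemma}\label{gcd}
There are a set $\cX$ of triples from $A$, and non-negative functions $\Phi_k$ on such triples, with
$$|\cX|+\sum_k\sum_T\Phi_k(T)\ll\tau^{1/30}n^3,$$
such that
$$G_{A_k}(T,T')\leq2^k\bigl(\Phi_k(T)+\Phi_k(T')\bigr)$$
whenever $T,T'\in A_k^3\setminus\cX$ lie in one fibre and $h(T,T')\leq2^k$.
\end{lemma}
\begin{proof}
Let $\cX$ consist of the triples $(a,b,c)$ for which $\{a,b\}$ or $\{a,c\}$ is exceptional. Fix the pin $a$, write $D=D_a$, and let $A_k^*$ be the set of $y\in A_k\setminus\{a\}$ for which $\{a,y\}$ is not exceptional. Put
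$$q_k(b,y)=\#\{y'\in A_k^*:D(b,y')\leq D(b,y)\}.$$
For $j\geq0$, set $w_{j,k}(b,y)=1/\max\{q_k(b,y),q_k(y,b)\}$ if $b,y\in A_k^*$, if $D(b,y)\leq C2^k$, and if this maximum is at most $M_{j+2}$. Otherwise set $w_{j,k}(b,y)=0$. These symmetric weights satisfy
\begin{equation}\label{harmonic}
\sum_yw_{j,k}(b,y)\ll\log\frac1{\tau_j},\qquad\sum_k2^{-k}\sum_yw_{j,k}(b,y)D(b,y)\ll\log\frac1{\tau_j}.
\end{equation}
The first bound is a harmonic sum. For the second, fix an integer $d\geq0$, and list the non-zero terms with $C2^{k-d-1}<D(b,y)\leq C2^{k-d}$ in increasing order of $D(b,y)$. Each $y$ occurs at most once, and $k$ does not decrease along the list. The $m$th term therefore has $m\leq q_k(b,y)\leq M_{j+2}$, so the list contributes $O(2^{-d}\log M_{j+2})$. Now sum over $d$.

Define
\begin{align*}
Z_{j,k}(a,b,c)&=\frac{\tau_j^{-2/3}}{2^k}\sum_{y,z}w_{j,k}(b,y)\bigl(w_{j,k}(c,z)+\one(z=c)\bigr)\sum_v|x_b-x_y|\one(z\in P_j),\\
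Z'_{j,k}(a,b,c)&=\frac1{2^k}\sum_v\eta_{j,k,v}(a,b)\one\bigl(c\in P_{(j-2)^+}\bigr),
\end{align*}
for $j\geq0$ and $j\geq1$ respectively. Let $\Phi_k(a,b,c)$ be the sum of all these quantities, evaluated at both $(a,b,c)$ and $(a,c,b)$. Summing first over $c$, and using (\ref{harmonic}) and Lemma \ref{sieve}(ii), we get
$$\sum_k\sum_TZ_{j,k}(T)\ll\tau_j^{1/3}\Bigl(\log\frac1{\tau_j}\Bigr)^2n^3,\qquad\sum_k\sum_TZ'_{j,k}(T)\ll\tau_j^{1/9}\theta_j^{-2}n^3.$$
Both are $O(\tau_j^{1/30}n^3)$, and the first assertion follows.

Now take $T=(a,b,c)$ and $T'=(a,b',c')$ as in the statement. Let $i_b$ be the largest $j\geq1$ with $\sigma_j(a,b)\leq3^{54}2^k$, or $0$ if there is none, and define $i_c$ likewise. The triangle inequality, (\ref{sym}) and Lemma \ref{sieve}(i) show that
\begin{equation}\label{inU}
y\in A_k^*,\quad D(b,y)\leq3^{54}2^k\quad\Longrightarrow\quad a,y\in U_{i_b,k},
\end{equation}
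and similarly for $c$. By symmetry we may assume that $i=i_c\leq i_b$. Put $l=i+2$ if $i_b\geq i+2$, and $l=i$ otherwise. Then $a,b\in U_{l,k}$ and $c\in U_{i,k}$. Splitting the interval from $\max(x_b,x_c)$ to $\log\rho_0$ at the points $\log\rho_j$ gives
$$G_v\leq\sum_{j=1}^l\eta_{j,k,v}(a,b)\one\bigl(c\in P_{(j-2)^+}\bigr)+G_v^*,$$
where $G_v^*=\min\{\log^+|\lambda|_v,(\log\rho_l-\max(x_b,x_c))^+\}$. The sum over $j$ is accounted for by the $Z'_{j,k}$, so it remains to bound $\sum_vG_v^*$.

Suppose first that $l=i+2$. Then $G_v^*\leq|x_c-x_{c'}|\one(b\in P_l)$. The $D$-ball of radius $2^{k+1}$ about $c$ has fewer than $M_{i+1}=\tau_l^{-2/3}$ points, so $w_{l,k}(c,c')\geq\tau_l^{2/3}$. Hence $\sum_vG_v^*\leq2^kZ_{l,k}(a,c,b)$.

Suppose instead that $l=i$, and put $Q=\tau_i^{-1/3}$. As $i_b\leq i+1$, the $D$-balls in $A_k^*$ about $b$ with radii $3^t2^k$, $0\leq t\leq54$, all have fewer than $M_{i+2}=Q^{54}$ points. For one of them, say $S_b$, the next has at most $Q|S_b|$ points. Then $b,b'\in S_b$, and
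$$w_{i,k}(y,y')\geq\frac1{Q|S_b|}\qquad(y,y'\in S_b).$$
Choose $S_c$ in the same way; by (\ref{inU}) it lies in $U_{i,k}$. For $y\in S_b$ and $z\in S_c$ we claim that
$$G_v^*\leq|x_b-x_y|\one(c\in P_i)+|x_{b'}-x_y|\one(z\in P_i)+|x_c-x_z|\one(b\in P_i).$$
We may assume that $G_v^*>0$, so that $b,c\in P_i$. If $z\in P_i$, the first two terms add up to at least $\log^+|\lambda|_v$. If not, then $x_z\geq\log\rho_i$, and the third term is at least $\log\rho_i-x_c$. This proves the claim. On averaging over $y$ and $z$ we obtain
$$\sum_vG_v^*\leq2^k\bigl(Z_{i,k}(a,b,c)+Z_{i,k}(a,b',c')+Z_{i,k}(a,c,b)\bigr),$$
which completes the proof.
\end{proof}

\section{The quadratic bound}\label{proof}

Suppose that Theorem \ref{main} is false, and take $A$ and $N$ from Lemma \ref{extremal}, with $N$ sufficiently large. The notation $o(\cdot)$ refers to $N\to\infty$ and is uniform in everything else. Put
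$$\tau=N^{-1.2},\qquad\beta=N^{-1.1}.$$

Call an invertible affine map of $K$ \emph{rich} if it sends at least $N^{-1/4}n$ points of $A$ into $A$. Let $\cT^*$ be the set of triples $T$ from $A$ such that $\nu_A(T)\geq N$, and such that at most $N^{0.76}$ rich maps fix the pin of $T$ and send $T$ into $A^3$. By Lemma \ref{rich} there are $O(N^{3/4}n)$ rich maps. Each, other than the identity, fixes the pin of at most $n^2$ triples. With Lemma \ref{extremal}(i), this gives
\begin{equation}\label{Tstar}
|A^3\setminus\cT^*|\ll N^{-1/400}n^3.
\end{equation}

Let $V\subseteq A$ and $\cT\subseteq\cT^*\cap V^3$. A \emph{cluster} is a non-empty intersection of $\cT$ with a fibre. We say that $(V,\cT)$ is \emph{clean} if every cluster has at least $N^{0.99}$ elements, and every point of $V$ occurs in at most $n^2/\log N$ elements of $V^3\setminus\cT$.

Choose $T=(a,b,c)$ uniformly from $V^3$. If $T\in\cT$, choose $T'=(a,b',c')$ uniformly from its cluster. Otherwise put $T'=T$, $\lambda=1$ and $G_v=0$. The pair $(T,T')$ has the same law as $(T',T)$. We abbreviate $h(T,T')$ and $G_V(T,T')$ to $h$ and $G$. In contrast with Lemma \ref{gcd}, we show that $G$ cannot be small on average.

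\begin{proposition}\label{key}
If $(V,\cT)$ is clean and $|V|\geq n/2$, then $\tau n>1$ and
$$1+\E h\ll\E G.$$
\end{proposition}
\begin{proof}
Given $a$, the move $b\mapsto b'$ defines a reversible Markov chain on $V$ that preserves the uniform measure. Let $b_0,b_1,b_2$ be consecutive states of the stationary chain, and put
$$\Lambda=\E D_a(b_0,b_2),$$
with the convention $D_a(a,a)=0$. We shall bound $\Lambda$ from above and below in terms of a truncated mean height $H$.

\smallskip
\emph{Step 1: the transition probabilities.} Let $W_a(b,y)$ be the probability, given $a$ and $b$, that $T\in\cT$ and $b'=y$. This is a symmetric matrix. Its row sums $\omega(a,b)$ are at most $1$, and cleanness gives
\begin{equation}\label{omega}
\E_b(1-\omega(a,b))\leq\frac4{\log N},\qquad\E_a(1-\omega(a,b))\leq\frac4{\log N}
\end{equation}
for every $a$ and every $b$, respectively. All entries are at most $N^{-0.99}$. If the map fixing $a$ and sending $b$ to $y$ is not rich, then $W_a(b,y)\leq2N^{-1.24}$. The other entries in a row add up to at most $N^{0.76-0.99}$. Hence
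\begin{equation}\label{diffuse}
\sum_yW_a(b,y)^2\ll N^{-1.22}.
\end{equation}
Some row has sum at least $1/2$, so $n\gg N^{1.22}$, and in particular $\tau n>1$.

\smallskip
\emph{Step 2: truncated distances.} At each place put $\rho(y)=\rho_v(y;V,\tau)$ and
$$d(y,z)=\log\max\{|y-z|_v,\rho(y),\rho(z)\}.$$
Call $y$ and $z$ \emph{close} if $|y-z|_v<\max\{\rho(y),\rho(z)\}$. Independent uniform points of $V$ are close with probability at most $4\tau$. We have $\rho(y)\leq|y-z|_v+\rho(z)$, and $e^d$ satisfies the triangle inequality; at finite places both statements hold with a maximum in place of the sum. Define
$$H_v=\E\bigl(d(a,b)-d(a,c)\bigr)^+,\qquad H=\sum_vH_v.$$
Only finitely many places contribute to this and the later sums. The largest distance among four distinct points of the plane is at least $\sqrt2$ times the smallest, so two distances with a common endpoint differ by a factor of at least $2^{1/4}$. Applying this to four random points shows that $H_v\gg1$ at every archimedean place. Thus
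\begin{equation}\label{Hbig}
H\gg1.
\end{equation}
If $c\in B(b,\rho(b))$, which has probability at least $\tau$, then $d(b,c)\leq\log\rho(b)+\epsilon_v\log2$. Therefore
\begin{equation}\label{diag}
\E\bigl(d(a,b)-\log\rho(b)\bigr)\leq H_v/\tau+\epsilon_v\log2.
\end{equation}

Fix any $a\in V$, put $s_0=\log\rho(a)$, and let $t(s)$ be the proportion of $V$ lying in $B(a,e^s)$. If $s\geq s_0$, if $y,z\in B(a,e^s)$, and if $z'\notin B(a,3^{\epsilon_v}e^s)$, then $d(y,z)\leq s+\epsilon_v\log2<d(y,z')$. Hence
$$H_v\geq\int_{s_0}^\infty t(s)^2\bigl(1-t(s+\epsilon_v\log3)\bigr)\,ds\geq\int_{s_0}^\infty t(s)^2(1-t(s))\,ds-\epsilon_v\log3.$$
Now $\log^+|\lambda|_v$ is the length of the set of $s$ for which $B(a,e^s)$ contains both of $b,c$ but not both of $b',c'$. The part of this set below $s_0$ has length $G_v$. A given $s$ belongs to the set with probability at most $\min(t^2,1-t^2)\leq4t^2(1-t)$. Using (\ref{Hbig}), we conclude that
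\begin{equation}\label{pin}
\E(h\mid a)\leq\E(G\mid a)+O(H)\qquad\text{for every }a\in V.
\end{equation}
By (\ref{Hbig}) and (\ref{pin}), it now suffices to prove that $H\ll\E G$.

\smallskip
\emph{Step 3: distant points.} At each place let $B(p,\Delta)$ be a smallest ball, with centre in $V$, that contains a proportion at least $1-\beta$ of $V$. Put $f_v(y)=\log^+(|y-p|_v/\Delta)$ and $f=\sum_vf_v$. We claim that the mean of $f$ on $V$ satisfies
\begin{equation}\label{far}
\E f\leq O(\E G)+o(H).
\end{equation}
If $f_v(a)>\epsilon_v\log2$ and $y,z\in B(p,\Delta)$, then
\begin{equation}\label{angle}
|y-z|_v\leq4^{\epsilon_v}e^{-f_v(a)}|y-a|_v.
\end{equation}
For distinct $a,y,z$, put
$$\psi_v(y,z)=\log\frac{\max\{|y-a|_v,|z-a|_v\}}{|y-z|_v}\geq-\epsilon_v\log2.$$
The product formula gives
\begin{equation}\label{psi}
\sum_v\psi_v(y,z)=D_a(y,z).
\end{equation}
By (\ref{angle}), we have $\psi_v(y,z)\geq f_v(a)-\epsilon_v\log4$ for $y,z\in B(p,\Delta)$. Given any $a$ and $v$, the points $b,b'$ are distinct and lie in this ball with probability $1-o(1)$. So (\ref{psi}) and (\ref{pin}) give
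$$f(a)\ll1+\E(h\mid a)\ll H+\E(G\mid a).$$
The set $V_0$ of Lemma \ref{extremal}(ii) therefore contributes $O(H/\log N+\E G)$ to $\E f$.

Next let $a\in V\setminus V_0$ have $f_v(a)>\epsilon_v\log2$. At least $(N^{-0.01}-2\beta)n^2$ triples with pin $a$ satisfy (\ref{useful}) and have their other entries in $B(p,\Delta)$. They have $\gg N^{-1.03}n^2$ distinct ratios $r$, and by (\ref{angle}) each of these satisfies $|r-1|_v\leq4^{\epsilon_v}e^{-f_v(a)}$. By (\ref{useful}) again, these ratios are taken by $\gg N^{-1.05}n^3$ triples $(y_1,y_2,y_3)\in V^3$. Apart from at most $4\tau n^3$ in which $y_2$ and $y_3$ are close, all these triples satisfy
$$d(y_2,y_1)-d(y_2,y_3)\geq f_v(a)-\epsilon_v\log4.$$
Hence $f_v\ll N^{1.05}H_v+\epsilon_v$ on $V\setminus V_0$. Since $f_v$ is non-zero on a proportion at most $\beta$ of $V$, the set $V\setminus V_0$ contributes $O(N^{-0.05}H)$ to $\E f$. This proves (\ref{far}).

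\smallskip
\emph{Step 4: the upper bound.} We show that
\begin{equation}\label{upper}
\Lambda\leq\frac{80}{81}H+o(H)+O(\E G).
\end{equation}
Fix $a$ and $v$; until the end of this step, expectations are conditional on $a$. Let $s_1$ be the least $s$ with $t(s)\geq1-\beta$. Set $x_a=s_0$ by convention, and let $\bar x_y$ be the point of $[s_0,s_1]$ nearest to $x_y$. Put
\begin{align*}
\delta&=\E|\bar x_b-\bar x_c|=2\int_{s_0}^{s_1}t(s)(1-t(s))\,ds,\\
\cE&=\E G_v+\E f_v+N^{-0.1}(\delta+\epsilon_v).
\end{align*}

We first control the effect of the truncation. The ball $B(a,e^{s_1})$ meets $B(p,\Delta)$, and $e^{s_1}\geq\Delta$. So $(x_b-s_1)^+\leq f_v(b)+\epsilon_v\one(x_b>s_1)\log3$, which has mean $O(\cE)$. At the lower end,
$$(s_0-x_b)^+-(s_0-x_{b'})^+\leq G_v+\one(x_b<s_0)(\bar x_{c'}-\bar x_c)^++(x_{c'}-s_1)^+.$$
Indeed, the left side is at most $G_v$ if $x_b\geq x_c$. If $x_b<x_c$, bound it by $\one(x_b<s_0)(x_{c'}-x_c)^+$, and split $[x_c,x_{c'}]$ at $s_0$ and $s_1$. As $b$ and $c$ are independent, the middle term on the right has mean at most $2\tau\int_{s_0}^{s_1}t(s)\,ds\leq\tau\delta/\beta$. The left side has a symmetric distribution, so its absolute value has mean $O(\cE)$. Thus
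\begin{equation}\label{clip}
\E\bigl|(x_b-\bar x_b)-(x_{b'}-\bar x_{b'})\bigr|\ll\cE,
\end{equation}
and the same holds for $c,c'$.

Write $X,Y,X',Y'$ for $\bar x_b,\bar x_c,\bar x_{b'},\bar x_{c'}$, and put $\xi=X-Y$, $\xi'=X'-Y'$ and $\zeta=X-X'$. Since $x_b-x_c=x_{b'}-x_{c'}$, it follows from (\ref{clip}) that $\E|\xi-\xi'|\ll\cE$. For the moment, regard each element of $V^3\setminus\cT$ as a cluster on its own, so that $T,T'$ are independent and identically distributed given their cluster. Let $F$ be the average of the conditional distribution functions of $X$ and $Y$ given the cluster. By concavity,
$$\frac14\E\bigl(|X-X'|+|Y-Y'|+|X-Y'|+|Y-X'|\bigr)=2\int\E\bigl(F(1-F)\bigr)\,ds\leq\delta.$$
Up to errors of at most $|\xi-\xi'|$, the four differences are $\zeta$, $\zeta$, $\zeta+\xi$ and $\zeta-\xi$. Therefore
$$\E|\zeta|+\E\max(|\zeta|,|\xi|)\leq2\delta+O(\cE).$$
Take a third independent element of the cluster, giving a value $X''$. The largest of the three distances among $X,X',X''$ is half their sum. On replacing the other two by $|\xi|$, we get
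$$3\,\E\max(|\zeta|,|\xi|)\geq\frac32\E|\zeta|+2\delta-O(\cE).$$
The last two inequalities yield $\E|\zeta|\leq\frac89\delta+O(\cE)$.

Let $\Pi$ be the transition operator of the chain, which is self-adjoint for the uniform probability measure on $V$. With $g_s(y)=\one(\bar x_y\leq s)-t(s)$, we have $\delta=2\int_{s_0}^{s_1}\langle g_s,g_s\rangle\,ds$ and
$$\E|\bar x_{b_0}-\bar x_{b_m}|=\delta-2\int_{s_0}^{s_1}\langle\Pi^mg_s,g_s\rangle\,ds\qquad(m=1,2).$$
Since $\Pi^2\geq\frac29\Pi-\frac1{81}$ as operators, the bound for $m=1$ and (\ref{clip}) give
$$\E|x_{b_0}-x_{b_2}|\leq\frac{80}{81}\delta+O(\cE).$$
Finally, $\max(x_b,s_0)$ differs from $d(a,b)$ by at most $\epsilon_v\log2$, and only when $a$ and $b$ are close. The mean of $\delta$ over $a$ is therefore at most $2H_v+O(\epsilon_v\tau)$. Averaging over $a$, summing over $v$ and using (\ref{far}), we obtain (\ref{upper}).

\smallskip
\emph{Step 5: the lower bound.} We show that
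\begin{equation}\label{lower}
\Lambda\geq H-o(H).
\end{equation}
Given $a$ and $v$, put
\begin{align*}
\tilde\psi(y,z)&=\max\{d(a,y),d(a,z)\}-d(y,z),\\
\kappa(y,z)&=\epsilon_v\bigl(\tau+\one(y,z\text{ close})\log(1/\tau)\bigr).
\end{align*}
Then $\E\tilde\psi(b,c)=H_v$ and $\E\kappa(b,c)\ll\epsilon_v\tau\log(1/\tau)$. We claim that there is a positive semidefinite kernel $\Psi$ on $V$ such that
\begin{align}
\Psi(y,z)&=\tilde\psi(y,z)+O\bigl(\kappa(a,y)+\kappa(a,z)+\kappa(y,z)\bigr),\label{K1}\\
\Psi(y,z)&\leq\psi_v(y,z)+O\bigl(\kappa(a,y)+\kappa(a,z)\bigr)\qquad(a,y,z\text{ distinct}).\label{K2}
\end{align}
Note first that the inequality for $\rho$ in Step 2 gives $\tilde\psi\leq\psi_v$ at finite places, and $e^{\tilde\psi}\leq e^{\psi_v}+1\leq3e^{\psi_v}$ at archimedean ones.

At a finite place we take $\Psi=\tilde\psi$. The condition $d(y,z)\leq s$ is an equivalence relation on $\{y:\rho(y)\leq e^s\}$, and $\tilde\psi(y,z)$ is the length of the set of $s$ for which $y,z$ lie in one class not containing $a$. So $\Psi$ is positive semidefinite.

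At an archimedean place, view $V$ inside $\mathbb{C}$. Let $\Psi(y,z)$ be the mean of $\psi_v(\tilde y,\tilde z)$, where $\tilde y,\tilde z$ are independent and uniform on the circles of radii $\tau\rho(y),\tau\rho(z)$ about $y,z$. If $\tilde y-a=e^{s+i\phi}$ and $\tilde z-a=e^{s'+i\phi'}$, then
$$\psi_v(\tilde y,\tilde z)=\sum_{m\geq1}\frac1me^{-m|s-s'|}\cos m(\phi-\phi').$$
Each term is a product of positive semidefinite kernels, and the Abel means of the series are bounded in absolute value by $|\psi_v|+\log2$. Hence $\Psi$ is positive semidefinite. By the mean value property of the logarithm,
$$\E\log|\tilde y-\tilde z|\geq\log\max\{|y-z|,\tau\rho(y),\tau\rho(z)\},$$
while $\log|\tilde y-\tilde z|\leq d(y,z)+2\tau$ always. Likewise $\log|\tilde y-a|\leq d(a,y)+\tau$, and its mean is $\log\max\{|y-a|,\tau\rho(y)\}=d(a,y)-O(\kappa(a,y))$. So $\log|\tilde y-a|$ is within $O(\kappa(a,y))$ of $d(a,y)$ in $L^1$. These estimates give (\ref{K1}), and they give (\ref{K2}) when neither $y$ nor $z$ is close to $a$. In the remaining case (\ref{K2}) follows from (\ref{K1}) and $\tilde\psi\leq\psi_v+\log3$. This proves the claim.

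The measure
$$\pi_a(y,z)=\frac1{|V|}\sum_bW_a(b,y)W_a(b,z)$$
is bounded by the law of $(b_0,b_2)$ given $a$, and vanishes if $y=a$ or $z=a$. The quadratic form defined by $\Psi$ is convex, and $W_a$ is symmetric, so
$$\sum_{y,z}\pi_a(y,z)\Psi(y,z)\geq\E_{b,c}\bigl(\omega(a,b)\omega(a,c)\Psi(b,c)\bigr).$$
Put $u(y)=\E_{b,c}|d(y,c)-d(b,c)|$, which has mean $2H_v$. The triangle inequality for $e^d$ gives $|\tilde\psi(b,c)|\leq|d(a,c)-d(b,c)|+\epsilon_v\log2$, and hence
$$\E_c|\tilde\psi(b,c)|\leq u(a)+u(b)+\epsilon_v\log2.$$
By (\ref{K1}) and (\ref{omega}), it follows that
$$\E_a\sum_{y,z}\pi_a(y,z)\Psi(y,z)\geq H_v-O\Bigl(\frac{H_v+\epsilon_v}{\log N}\Bigr).$$
By (\ref{diffuse}) we have $\pi_a(y,y)\ll N^{-1.22}/|V|$. So (\ref{K1}) and (\ref{diag}) show that the terms with $y=z$ contribute $O(N^{-0.02}(H_v+\epsilon_v))$. To the other terms we apply (\ref{K2}), noting that the marginals of $\pi_a$ are bounded by the uniform measure. Summing over $v$, and using (\ref{psi}) and (\ref{Hbig}), we arrive at
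$$\Lambda\geq\E_a\sum_{y\neq z}\pi_a(y,z)D_a(y,z)\geq H-o(H).$$
This is (\ref{lower}). Comparison with (\ref{upper}) gives $H\ll\E G$, and the proposition follows.
\end{proof}

It remains to set Proposition \ref{key} against Lemma \ref{gcd}. The mean of $h$ may be dominated by a few very large values, so we remove these one dyadic range at a time.

\begin{proof}[Proof of Theorem \ref{main}]
To \emph{clean} a pair $(V,\cT)$, repeat the following operations for as long as either is possible. Discard from $\cT$ a cluster with fewer than $N^{0.99}$ elements; or delete from $V$ a point occurring in more than $n^2/\log N$ elements of $V^3\setminus\cT$, and restrict $\cT$ to the new $V^3$.

Choose $k_1\geq0$ so that every fibre of triples from $A$ has diameter at most $2^{k_1}$. Clean $(A,\cT^*)$ to obtain $(A_{k_1},\cT_{k_1})$. Suppose that we have a clean pair $(A_k,\cT_k)$ whose clusters have diameter at most $2^k$. For $T\in\cT_k$, let $\gamma_k(T)\leq1$ be the mean of $2^{-k}h(T,T')$ over $T'$ in the cluster of $T$, and put $\gamma_k(T)=0$ for other $T$. If $k\geq1$, discard every $T\in\cT_k$ with
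\begin{equation}\label{rule}
\sum_{l=k}^{k_1}\gamma_l(T)>\frac14,
\end{equation}
and clean the result to obtain $(A_{k-1},\cT_{k-1})$. By the triangle inequality, the new clusters have diameter at most $2^{k-1}$. The construction ensures that
\begin{equation}\label{total}
\sum_l\gamma_l(T)\leq\frac54\qquad\text{for every }T.
\end{equation}

At any stage, let $L$ be the number of elements of $A^3$ that lie outside $\cT^*$ or have been discarded, either in a small cluster or under (\ref{rule}). Each deletion of a point removes more than $n^2/\log N$ of these elements from the current $V^3$. So at most $Ln^{-2}\log N$ points have been deleted. At most $n^3/N$ fibres meet $\cT^*$, and each loses its cluster at most once, so small clusters contribute at most $N^{-0.01}n^3$ to $L$. With (\ref{Tstar}), this shows that $|A_{k_1}|\geq n/2$.

Now let $0\leq k\leq k_1$, and suppose that $|A_k|\geq n/2$. Then $\tau n>1$ by Proposition \ref{key}, and Lemma \ref{gcd} applies to $A_k\subseteq\cdots\subseteq A_{k_1}$. Write $\E_l$ for the expectation attached to $(A_l,\cT_l)$. We use the lemma when $T,T'\notin\cX$, and the bound $G\leq h$ otherwise. By (\ref{total}),
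$$\sum_{l=k}^{k_1}2^{-l}\E_lG\ll\frac1{n^3}\sum_{l=k}^{k_1}\Bigl(\sum_T\Phi_l(T)+\sum_{T\in\cX}\gamma_l(T)\Bigr)\ll\tau^{1/30}=N^{-1/25}.$$
Proposition \ref{key} then gives
\begin{equation}\label{final}
\sum_{l=k}^{k_1}\Bigl(2^{-l}+\frac1{n^3}\sum_T\gamma_l(T)\Bigr)\ll N^{-1/25},
\end{equation}
with an implied constant independent of $k$ and $k_1$. If $k\geq1$, it follows that only $O(N^{-1/25}n^3)$ triples are discarded under (\ref{rule}) before $A_{k-1}$ is formed. So at that stage $L\ll N^{-1/400}n^3$, and $|A_{k-1}|\geq n/2$.

By downward induction, (\ref{final}) holds with $k=0$. Its left side is then at least $1$, which is impossible for large $N$.
\end{proof}

\section{Potential improvements}\label{further}

We mention three questions that our argument does not settle.

First, we have made no attempt to obtain a reasonable value of $c_0$. The proof is effective, but the constant it gives is minute. It would be interesting to know how close progressions and lattice sections come to being extremal.

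Second, one may ask whether some single $a\in A$ always satisfies $|(A-a)/(A-a)|\gg n^2$. Most of our argument uses only that the fibres are large. The exception is Lemma \ref{extremal}(ii), which relies on different pins sharing their ratios, and which we needed for the distant points in Step 3 of the proof of Proposition \ref{key}.

Third, it is natural to hope that, for every $L\geq1$, at most $O(n^2/L^2)$ ratios are taken by more than $Ln$ triples. This holds for a progression. In general it would imply that any fixed positive proportion of the triples already determines $\gg n^2$ ratios. Our method needs almost all triples to lie in large fibres, since the gain in (\ref{upper}) is only a small constant factor.

\end{document}
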